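\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\IC}{\mathbf C}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gin}{Gin}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Brown measures and Ginibre statistics]{Ginibre statistics for polynomials in Haar unitary and deterministic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
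\maketitle

\begin{abstract}
We prove bulk universality for non-normal polynomials in independent Haar unitary matrices and bounded deterministic matrices. At a regular point the eigenvalues, magnified by $\sqrt N$, converge to the Ginibre point process, whose intensity is the density of the Brown measure. For an element $p$ of the group algebra of a free group which commutes only with the polynomials in $p$, this holds on the whole support of the Brown measure, outside a closed set of zero area. Examples include non-symmetric random walks on free groups and the free sum $u_2+u_3$.
\end{abstract}

\section{Introduction}

Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} have just shown that the eigenvalue distribution of any polynomial in independent GUE matrices converges to the Brown measure of the corresponding free operator; see also \cite{CGH}, \cite{Han}. The question goes back to Biane and Lehner \cite{BL}. They computed Brown measures of operators such as $u_n+u_\infty$, where $u_n$ and $u_\infty$ generate free copies of $\mathbf Z_n$ and $\mathbf Z$, and compared them with simulated spectra of unitary matrix models. For some of these models the global limit was later established in \cite{GKZ}, \cite{BD}. The aim of this paper is to describe the spectra of general unitary models at the scale of individual eigenvalues.

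Consider a polynomial in independent Haar unitary $N\times N$ matrices, their inverses, and bounded deterministic matrices having a limit $*$-distribution. We show that near a regular point its eigenvalues, magnified by $\sqrt N$, converge to the Ginibre process (Theorem~\ref{thm:main}). Regularity is a condition on the limit operator alone. For an element $p$ of the group algebra of a free group whose centralizer is $\IC[p]$, the conclusion holds at every point of the support of the Brown measure outside a closed set of zero area (Theorem~\ref{thm:free}).

Ginibre statistics are known for matrices with independent entries \cite{TV}, \cite{MO}, \cite{DY} and for deformed Ginibre matrices \cite{ASS}. For \emph{self-adjoint} polynomials in Wigner matrices, bulk universality was obtained very recently by Guionnet, Huang and Wang \cite{GHW}. These results use independent entries or an additive Gaussian part, and neither is present here.

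Our proof needs no local law and no bound on the least singular value. We condition on a single eigenvalue, and deduce that the eigenvalues in a microscopic disk are asymptotically a mixture of determinantal processes attached to spaces of holomorphic functions. A bound on ratios of characteristic polynomials then shows, by Lagrange interpolation, that these spaces fill up the Fock space.

Several ingredients have predecessors. The Kac--Rice formula was applied to non-hermitian matrices by Fyodorov \cite{Fy}, and the colour-flavour identity of Zirnbauer \cite{Zi} was applied to their determinants in \cite{FK}. Our stability condition is of the kind introduced by King \cite{Ki}. Our formula for the Brown measure extends that of Haagerup and Larsen \cite{HL}, and is a unitary counterpart of the formulas for semicircular pencils in \cite{Ka}, \cite{CKMYZ}. Conditional measures in a bounded window were studied in \cite{GP}, \cite{KM}, and comparison with the Bergman kernel is familiar from \cite{Be}.

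We do not treat the edge of the spectrum or the singular part of the Brown measure. We prove that regular points are generic only when the deterministic matrices generate an algebra of bounded dimension.

Section 2 contains preliminaries and the two theorems. In section 3 we compute the Brown measure. Sections 4 and 5 give the estimates on random determinants, and section 6 identifies the local limit. Section 7 deals with free groups and section 8 with examples.

\section{Preliminaries}

\subsection{Determinants and Brown measures}
Let $(\cM,\tau)$ be a finite von Neumann algebra with a faithful normal tracial state. On $M_m(\cM)$ we use the trace $\Tr=\Tr_m\otimes\tau$, the norm $\|x\|_2=(\Tr x^*x)^{1/2}$ and the Fuglede--Kadison determinant $\Delta(x)=\exp\Tr\log|x|$. When $\cM=M_N=M_N(\IC)$ we have $\Delta(x)^N=|\det x|$.

The Brown measure of $x\in\cM$ is $\mu_x=\frac1{2\pi}\nabla^2\log\Delta(z-x)$. We recall from \cite{Br} that $\Delta$ is multiplicative, also over the diagonal blocks of a triangular matrix, and that $\log\Delta$ is subharmonic along holomorphic families. Moreover
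\begin{equation}\label{eq:brown}
\int z^n\,d\mu_x=\tau(x^n),\qquad \int|z|^{2n}\,d\mu_x\le\|x^n\|_2^2 .
\end{equation}

\subsection{The Ginibre process}
For $\rho>0$, $\Gin_\rho$ is the determinantal point process on $\IC$ with kernel
$$\rho\exp\big(\pi\rho(\zeta\bar\omega-|\zeta|^2/2-|\omega|^2/2)\big),$$
and $\Gin_0$ is the empty process. Convergence to $\Gin_\rho$ will mean convergence in law for the vague topology, together with vague convergence of all correlation measures.

\subsection{Linear systems}
Fix $m=m_1+\dots+m_k$. Let $\cB=\bigoplus_iM_{m_i}\subset M_m$, let $d=\dim\cB$, and let $\cE:M_m(\cM)\to\cB$ be the trace preserving conditional expectation. Let $u_1,\dots,u_k$ be free Haar unitaries, free from $\cM$, and $U_1,\dots,U_k$ independent Haar unitary $N\times N$ matrices. We put
$$u=\bigoplus_i1_{m_i}\otimes u_i,\qquad U=\bigoplus_i1_{m_i}\otimes U_i .$$
Both commute with $\cB$. A \emph{system} is a column $c=\binom ab$, with $a,b\in M_m(\cM)$, such that $c^*c$ is invertible. We are interested in the operator $a-ub$.

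Every polynomial $p$ in the $u_i^{\pm1}$ with coefficients in $\cM$ reduces to this form. Introduce one coordinate for each occurrence of a letter $u_i^{\pm1}$ in a monomial. This gives
$$p=p_0+x_1(1-vx_2)^{-1}vx_3,\qquad v=\varpi u+(1-\varpi)u^*,$$
where $p_0\in\cM$, $\varpi\in\cB$ is a diagonal projection, the $x_j$ are matrices over $\cM$, and $x_2$ is strictly triangular in some ordering of the coordinates. For $z\notin\sigma(p_0)$ put $y=x_2+x_3(z-p_0)^{-1}x_1$ and
\begin{equation}\label{eq:lin}
a(z)=\varpi+(1-\varpi)y,\qquad b(z)=1-\varpi+\varpi y .
\end{equation}
This is a system, since $\varpi a+(1-\varpi)b=1$, and $a-ub=(\varpi-(1-\varpi)u)(1-vy)$. Taking Schur complements we get $\Delta(z-p)=\Delta(z-p_0)\Delta(a(z)-ub(z))$. In the same way, for $\cM=M_N$, the eigenvalues of $p(U_1,\dots,U_k)$ outside $\sigma(p_0)$ are the zeros of $\det(a(z)-Ub(z))$.

\subsection{Regular systems}
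Elements of $\cB$ act diagonally on columns. A subspace $V\subset\IC^m$ is \emph{graded} if its projection $\varpi_V$ belongs to $\cB$. We denote by $\nu(V)$ the trace of the kernel projection of $(1-\varpi_V)c$. For self-adjoint $s\in\cB$ and positive definite $\alpha,\beta\in\cB$ we put
\begin{gather*}
Q(s)=a^*sa-b^*sb,\qquad \Sigma=(a^*\alpha a+b^*\beta b)^{-1},\\
\Psi(\alpha,\beta)=-\Tr\log\Sigma-\log\det(\alpha+\beta).
\end{gather*}
The function $\Psi$ is homogeneous of degree zero. Its critical points are the solutions of
\begin{equation}\label{eq:crit}
\cE(a\Sigma a^*)=\cE(b\Sigma b^*)=(\alpha+\beta)^{-1}.
\end{equation}

\begin{Definition}
A system is \emph{regular} if it has the following properties.
\begin{itemize}
\item[(S)] $\nu(V)<\dim V$ for every graded $V\ne0,\IC^m$.
\item[(N)] $Q(s)\ne0$ for every self-adjoint $s\ne0$ in $\cB$.
\item[(B)] $\Psi$ has a critical point with $\alpha,\beta>0$.
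\end{itemize}
\end{Definition}

Condition (S), stability, prevents the determinant from factoring. Condition (N) excludes a hidden hermitian symmetry, and (B) says that we are in the bulk of the spectrum.

\begin{Theorem}\label{thm:main}
Let $c_N(z)=\binom{a_N(z)}{b_N(z)}$ be systems over $M_N$, holomorphic in a disk around $z_0$, with $c_N$ and $(c_N^*c_N)^{-1}$ bounded uniformly in $z$ and $N$. Suppose that for each $z$ the entries of $c_N(z)$ converge in joint $*$-distribution to those of a holomorphic family of systems $c(z)$, and that $c(z_0)$ is regular. Then $\phi(z)=2\log\Delta(a(z)-ub(z))$ is real analytic near $z_0$. If $\lambda_j$ are the zeros of
$$f_N(z)=\det(a_N(z)-Ub_N(z)),$$
then the points $\sqrt N(\lambda_j-z_0)$ converge to $\Gin_\rho$, where $\rho=\frac1{4\pi}\nabla^2\phi(z_0)$.
\end{Theorem}

For the system \eqref{eq:lin}, $\rho$ is the density of $\mu_p$ at $z_0$.

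\begin{Theorem}\label{thm:free}
Let $p\in\IC[F_k]$, where $F_k$ is the free group on $u_1,\dots,u_k$, and suppose that the centralizer of $p$ in $\IC[F_k]$ is $\IC[p]$. There is a closed set $\Gamma$ of zero area such that, near each $z_0\in\operatorname{supp}\mu_p\setminus\Gamma$, the measure $\mu_p$ has a positive real analytic density $\rho$, and the eigenvalues of $\sqrt N(p(U_1,\dots,U_k)-z_0)$ converge to $\Gin_{\rho(z_0)}$.
\end{Theorem}

Some hypothesis on $p$ is to be expected: for $p=q^2$ the spectrum near $z_0$ is a superposition of the images of two pieces of the spectrum of $q$.

Below, $C$ and $\eps$ denote positive constants which do not depend on $N$ and may change from line to line.

\section{The Brown measure of a system}

A \emph{change of gauge} replaces $c$ by $gch$, with $g\in\cB$ and $h\in M_m(\cM)$ invertible. It preserves (S), (N) and (B). It replaces $a-ub$ by $g(a-ub)h$, and $\Psi(\alpha,\beta)$ by $\Psi(g^*\alpha g,g^*\beta g)+2\log\Delta(gh)$. So a system with a critical point $(\alpha_0,\beta_0)$ can be put in the \emph{normal form}
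\begin{equation}\label{eq:normal}
\alpha_0+\beta_0=1,\qquad a^*\alpha_0a+b^*\beta_0b=1,\qquad \cE(aa^*)=\cE(bb^*)=1,
\end{equation}
in which the critical value is $0$.

\subsection{Stability}

\begin{Lemma}\label{lem:stable}
Suppose that (S) holds.
\begin{itemize}
\item[(i)] For $x\in\cB$ we have $\inf_h\|xc-ch\|_2\ge\eps\dist(x,\IC1)$.
\item[(ii)] For self-adjoint $x\in\cB$ of trace zero, $\Psi(e^x,e^x)\ge\eps\|x\|-C$. Moreover $\nu(V)\le\dim V-\eps$ for all graded $V\ne0,\IC^m$.
\end{itemize}
The bounds in (ii) persist for all systems whose function $\Psi$ is close enough to that of $c$ on a suitable compact set.
\end{Lemma}

\begin{proof}
(i) The infimum is attained, and it is a seminorm in $x$. So it suffices to show that $xc=ch$ forces $x$ to be scalar. If not, after subtracting an eigenvalue, the kernel $V$ and the range $V'$ of $x$ are nonzero proper graded subspaces. The kernel of $h$ has dimension $\nu(V)$, and its range has dimension at most $\nu(V')$. Hence $m\le\nu(V)+\nu(V')<m$, which is absurd.

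(ii) Let $P_t$ be the range projection of $e^{tx/2}c$. The first two derivatives of $t\mapsto\Psi(e^{tx},e^{tx})$ are $\Tr xP_t$ and $\|(1-P_t)xP_t\|_2^2$, so this function is convex. Let $x_1<\dots<x_l$ be the eigenvalues of $x$, let $V_j$ be the sum of the first $j$ eigenspaces, and let $q_j$ be the kernel projection of $(1-\varpi_{V_j})c$, with $V_0=0$. As $t\to\infty$,
$$e^{tx/2}c\sum_je^{-tx_j/2}(q_j-q_{j-1})\longrightarrow\sum_j(\varpi_{V_j}-\varpi_{V_{j-1}})c(q_j-q_{j-1})$$
in norm, and the limit is injective. Therefore $P_t$ converges in $L^2$ to the range projection of the limit. The slope at infinity is thus
$$\sum_jx_j(\nu(V_j)-\nu(V_{j-1}))=\sum_{j<l}(x_{j+1}-x_j)(\dim V_j-\nu(V_j))>0 .$$
By convexity and compactness there is $t_0$ such that $\Psi(e^{t_0x},e^{t_0x})>\Psi(1,1)+1$ whenever $\|x\|=1$. This condition is open. By convexity it implies the first bound, and the formula for the slope then gives the second.
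\end{proof}

\subsection{The critical point}
A \emph{split} of $\gamma\in\cB$ is a decomposition $\gamma=\alpha+\beta$ with $\alpha,\beta>0$.

\begin{Lemma}\label{lem:split}
Let $c$ be regular and in normal form. Every $\gamma>0$ with $\det\gamma=1$ has a split with $\alpha,\beta\ge\eps\gamma$ and
$$\Psi(\alpha,\beta)\ge\eps\min(\|\log\gamma\|,\|\log\gamma\|^2).$$
\end{Lemma}

\begin{proof}
When $\|\log\gamma\|$ is large, take $\alpha=\beta=\gamma/2$ and use Lemma~\ref{lem:stable}. For $\gamma$ in a compact set, put $X=\gamma^{-1}$, $R=(X+t)^{-1}$ and
$$\alpha=\int_0^\infty R\alpha_0R\,dt,\qquad\beta=\int_0^\infty R\beta_0R\,dt .$$
This is a split of $\gamma$. Let $S=(\Sigma+t)^{-1}$. By \eqref{eq:normal},
$$\Psi=\Tr\log X-\Tr\log\Sigma=\int_0^\infty\Tr\big[\alpha_0(\cE(aSa^*)-R)+\beta_0(\cE(bSb^*)-R)\big]dt .$$
Expanding, and using $\cE(aa^*)=1$, we find
$$\cE\big[(aS-Ra)(\Sigma+t)(aS-Ra)^*\big]=\cE(aSa^*)-R+R\big(\cE(a\Sigma a^*)-X\big)R,$$
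and similarly for $b$. After integration against $\alpha_0$ and $\beta_0$, the last terms contribute $\Tr[(a^*\alpha a+b^*\beta b)\Sigma]-\Tr\gamma X=0$. Since $aS-Ra=R(Xa-a\Sigma)S$, we obtain
$$\Psi=\int_0^\infty\Big(\|\alpha_0^{1/2}R(Xa-a\Sigma)S^{1/2}\|_2^2+\|\beta_0^{1/2}R(Xb-b\Sigma)S^{1/2}\|_2^2\Big)dt .$$
This is at least $\eps\|Xc-c\Sigma\|_2^2$, and Lemma~\ref{lem:stable}(i) applies.
\end{proof}

Condition (N) gives $\|Q(s)\|_2\ge\eps\|s\|$. The second derivative of $t\mapsto\Psi(\alpha+ts,\beta-ts)$ is $-\|\Sigma^{1/2}Q(s)\Sigma^{1/2}\|_2^2$, so $\Psi$ is strictly concave on the splits of a given $\gamma$. For $\gamma$ near $\alpha_0+\beta_0$ its maximum over splits is therefore an analytic function of $\gamma$. By Lemma~\ref{lem:split} this function has a nondegenerate minimum, modulo scaling, at $\alpha_0+\beta_0$. So the critical point is nondegenerate modulo scaling, and it persists under perturbations.

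In the situation of Theorem~\ref{thm:main}, the functions $\Psi$ of $c_N(z)$ converge locally uniformly, with all their derivatives in $(\alpha,\beta,z)$, to that of $c(z)$. Hence on a small disk $\Omega$ around $z_0$, and for $N$ large, the systems $c(z)$ and $c_N(z)$ are regular. All the above constants, and the gauges leading to normal form, are uniform. We denote by $\phi_N(z)$ the critical value for $c_N(z)$. It converges with all derivatives to the critical value for $c(z)$, which is real analytic. We now identify the latter with $\phi$.

\subsection{The Fuglede--Kadison determinant}

\begin{Lemma}\label{lem:nb}
Let $\varpi\in\cB$ be a projection. Suppose that $\varpi a+(1-\varpi)b$ is unitary, $\cE(aa^*)\le1$ and $\cE(bb^*)\le1$. Then $\Delta(a-ub)=1$.
\end{Lemma}

\begin{proof}
We may assume that $\varpi a+(1-\varpi)b=1$. Then $a=\varpi+t_-$ and $b=1-\varpi+t_+$, where $t_-=(1-\varpi)a$ and $t_+=\varpi b$. The positive matrix $1-\cE(aa^*)$ has zero $\varpi$-corner, and $1-\cE(bb^*)$ has zero $(1-\varpi)$-corner. Hence
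\begin{equation}\label{eq:nb}
\cE(t_-\varpi)=\cE(t_+(1-\varpi))=0,\qquad\cE(t_+t_+^*)+\cE(t_-t_-^*)\le1 .
\end{equation}
We have $a-ub=(\varpi-(1-\varpi)u)(1-T)$ with $T=ut_++u^*t_-$, and the first factor is unitary.

By \eqref{eq:nb}, in the expansion of $T^n$ every coefficient which separates $u_i^{\pm1}$ from $u_i^{\mp1}$ is centered. By freeness $\Tr T^n=0$, and $\cE(T^nT^{*n})$ is the image of $1$ under the $n$-th iterate of $x\mapsto\cE(t_+xt_+^*+t_-xt_-^*)$. So $\cE(T^nT^{*n})\le1$. By \eqref{eq:brown}, the Brown measure of $T$ is carried by the closed unit disk and its holomorphic moments vanish. Thus $\Delta(1-rT)=1$ for $0<r<1$. As $r\to1$, upper semicontinuity gives $\Delta(1-T)\ge1$. The inequality $|1-rz|\ge r|1-z|$, valid for $|z|\le1$, gives $\Delta(1-T)\le1$.
\end{proof}

Suppose that $\alpha,\beta>0$, $\alpha+\beta=1$ and $a^*\alpha a+b^*\beta b=1$, and put $\kappa=(\alpha\beta)^{1/2}$. We define a \emph{dual pair} $a',b'$ by completing the first column of
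$$W=\begin{pmatrix}\alpha^{1/2}a&\beta^{1/2}b'\\-\beta^{1/2}b&\alpha^{1/2}a'\end{pmatrix}$$
to a unitary. If $\cE(aa^*)=\cE(bb^*)=1$, then $WW^*=1$ shows that $\cE(a'a'^*)=\cE(b'b'^*)=1$. The identity
$$\begin{pmatrix}a^*\kappa&-b^*\kappa\\-u^*&1\end{pmatrix}\begin{pmatrix}\beta^{-1/2}&0\\0&\alpha^{-1/2}\end{pmatrix}W=\begin{pmatrix}1&0\\ *&a'-u^*b'\end{pmatrix}$$
gives $\Delta(a'-u^*b')=\Delta(a-ub)$. For $\cM=M_N$ it gives
\begin{equation}\label{eq:dual}
\det(a'-U^*b')=\det W\cdot\overline{\det(a-Ub)} .
\end{equation}

\begin{Proposition}\label{prop:FK}
At a critical point with $\alpha,\beta>0$ we have $\Psi(\alpha,\beta)=2\log\Delta(a-ub)$.
\end{Proposition}

\begin{proof}
Pass to normal form. Apply Lemma~\ref{lem:nb}, with $M_2(\cB)$ in place of $\cB$, to $\hat a=a\oplus b'$, $\hat b=b\oplus a'$ and the projection $\varpi=\left(\begin{smallmatrix}\alpha&\kappa\\\kappa&\beta\end{smallmatrix}\right)$. The matrix
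$$\varpi\hat a+(1-\varpi)\hat b=\begin{pmatrix}\alpha^{1/2}&-\beta^{1/2}\\\beta^{1/2}&\alpha^{1/2}\end{pmatrix}W$$
is indeed unitary. We get $1=\Delta(a-ub)\Delta(b'-ua')=\Delta(a-ub)^2$.
\end{proof}

\subsection{Finite dimensional coefficients}

\begin{Proposition}\label{prop:generic}
Let $c(z)$ be a holomorphic and semialgebraic family of systems over $\cM=M_r$, defined on a disk and satisfying (S) at each point. Suppose that $\phi(z)=2\log\Delta(a(z)-ub(z))$ is not identically $-\infty$.
\begin{itemize}
\item[(i)] Outside a semialgebraic set of dimension at most one, either $c(z)$ is regular or $\phi$ is harmonic near $z$.
\item[(ii)] On the open set where (N) holds, $\nabla^2\phi$ is a locally bounded function.
\end{itemize}
\end{Proposition}

\begin{proof}
Consider first a point where (N) holds. Let $\Theta(\gamma)$ be the maximum of $\Psi(\alpha,\gamma-\alpha)$ over $0\le\alpha\le\gamma$. The maximizer is unique by strict concavity, and $\Theta$ attains its minimum by Lemma~\ref{lem:stable}. Choose the gauge so that the minimum is at $\gamma=1$ and $\Sigma=1$ at the maximizer $(\alpha,\beta)$. Put $A=\cE(aa^*)$, $B=\cE(bb^*)$ and $Z=A-B$.

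Maximality in $\alpha$ gives $Z_-\alpha=Z_+\beta=0$. Differentiating $\Theta(g^*g)=\max\Psi(g^*\alpha g,g^*(1-\alpha)g)$ at $g=1$ gives $A\alpha+B\beta=1$. It follows that $A+Z_-=B+Z_+=1$. Hence
$$A\le1,\qquad B\le1,\qquad A\alpha=\alpha,\qquad B\beta=\beta .$$
Let $V_0=\ker\alpha$ and $V_1=\ker\beta$. The range projection of the isometry $\binom{\alpha^{1/2}a}{\beta^{1/2}b}$ has full trace on $V_1\oplus V_0$, so its range contains this subspace. This shows that $\nu(V_0+V_1)\ge\dim(V_0+V_1)$. By (S) there are two cases. If $V_0+V_1=0$, the system is regular. Otherwise $\alpha$ is a projection and Lemma~\ref{lem:nb} applies. In both cases $\phi=\min\Theta$.

Keep the optimal $\gamma$ fixed and move $z$. By strong concavity in $\alpha$, the maximum is bounded above by its first order expansion plus $C|\delta z|^2$, locally uniformly. So $\phi$ is semiconcave as well as subharmonic, which proves (ii).

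In the second case we have, in the original gauge, $\phi=2\log\Delta(\varpi a+(1-\varpi)b)$ for an idempotent $\varpi\in\cB$ which a change of gauge brings into the situation of Lemma~\ref{lem:nb}. The first equalities in \eqref{eq:nb} say that $\varpi$ is a critical point of $\det(\varpi a+(1-\varpi)b)$ on the complex manifold of idempotents. On the semialgebraic set where this case occurs, we may choose $\varpi(z)$ semialgebraic, hence smooth outside a set of dimension at most one. Where it is smooth, the determinant is holomorphic in $z$ by criticality, and $\phi$ is harmonic.

It remains to treat an open set on which (N) fails. Off a set of dimension at most one, we can choose a smooth self-adjoint $s(z)\ne0$ with $Q(s)=0$. The range of $c$ is isotropic for $s\oplus(-s)$, so $\nu(\ker s)\ge\dim\ker s$. By (S), $s$ is invertible, and the range of $c$ is its own orthogonal for this form. Applying $\partial_z$ to $Q(s)=0$ now gives $\partial_zc+xc=ch$, with $x=s^{-1}\partial_zs\in\cB$ and some $h$. This linear equation for $(x,h)$ has holomorphic coefficients, so it has local holomorphic solutions off a set of dimension at most one. Integrating, $c(z)$ is obtained from a constant system by a holomorphic change of gauge. Hence $\phi$ is harmonic.
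\end{proof}

\section{The second moment of the determinant}

In sections 4 to 6 we are in the situation of Theorem~\ref{thm:main}, with $z,w\in\Omega$ and $N$ large. A \emph{modification} of $c_N(z)$ is a column $c$ such that the rank and the norm of $c-c_N(z)$ are bounded independently of $N$. It is \emph{nondegenerate} if also $c^*c\ge\eps$. Constants may depend on these bounds. The inequalities $\|Q(s)\|_2\ge\eps\|s\|$ and those of Lemma~\ref{lem:stable} hold for nondegenerate modifications. A \emph{pinned} Haar measure is the law of $U$ conditioned on the values of each $U_i$ on a subspace of dimension $m_i$.

We use the fermionic colour-flavour identity \cite{Zi}, written for determinants (compare \cite{FK}). Let $q_i\in M_N$ be projections of rank $N_i$. Let $U_i'$ be independent Haar unitaries on their ranges, extended by zero, and form $q$ and $U'$ in the same way as $U$. For arbitrary $a,b,a',b'\in M_m(M_N)$,
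\begin{multline}\label{eq:cf}
\E\det(a-U'b)\det(a'-U'^*b')\\
=\int_{\cB}\det\begin{pmatrix}a&Yqb'\\-Y^*qb&a'\end{pmatrix}\prod_iC_i\det(1+Y_i^*Y_i)^{-N_i}\,dY .
\end{multline}
Here $Y=\bigoplus Y_i$, and $dY$ is the invariant measure on the product of the Grassmannians of $m_i$-planes in $\IC^{2m_i}$, in which $\cB$ is a chart. The constants $C_i=O(N^{m_i^2})$ normalize the total mass to one.

\begin{Proposition}\label{prop:second}
For every modification $c$ of $c_N(w)$ and every pinned Haar measure,
$$\E|\det(a-Ub)|^2\le CN^{1/2}e^{N\phi_N(w)} .$$
\end{Proposition}

\begin{proof}
We may assume that $c_N(w)$ is in normal form, with critical point $(\alpha,\beta)$, so that $\phi_N(w)=0$. By polar decomposition we may also assume that $a^*\alpha a+b^*\beta b=1$, at the cost of a bounded factor in the determinant. Choose a dual pair. Then $\cE(aa^*)$, $\cE(bb^*)$, $\cE(a'a'^*)$ and $\cE(b'b'^*)$ are all $1+O(1/N)$. Multiplying $a$ on the left by a fixed unitary commuting with $\cB$ changes none of the quantities used below. So we may suppose that $U=(1-q)+U'$, with $N_i=N-m_i$.

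Apply \eqref{eq:dual}, then \eqref{eq:cf} with $a-(1-q)b$ and $a'-(1-q)b'$ in place of $a$ and $a'$. Put
$$\alpha_Y=(1+YY^*)^{-1},\qquad\alpha_Y'=(1+Y^*Y)^{-1},\qquad\kappa_Y=\alpha_YY .$$
Absorb the weight in \eqref{eq:cf} by multiplying the rows in the range of $q$ by $\alpha_Y^{1/2}$ in the first block and by $\alpha_Y'^{1/2}$ in the second. We obtain
$$\E|\det(a-Ub)|^2\le CN^d\int|\det\tilde M|\,dY,$$
where $\tilde M$ is bounded uniformly in $Y$, and differs in a bounded number of rows from
$$M=\begin{pmatrix}\alpha_Y^{1/2}a&\alpha_Y^{1/2}Yb'\\-\alpha_Y'^{1/2}Y^*b&\alpha_Y'^{1/2}a'\end{pmatrix}.$$
We have $\|M\|_2^2=2m+O(1/N)$. The inequality $\log t\le t-1-\eps(t-1)^2$ holds for bounded $t$. Applied to the eigenvalues of $\tilde M^*\tilde M$, it yields
$$|\det\tilde M|\le C\exp(-\eps N\|M^*M-1\|_2^2).$$

The upper left block of $M^*M-1$ is $Q(\alpha_Y-\alpha)$. The lower left block is $b'^*\kappa xa-a'^*\kappa xb$, with $x=\kappa^{-1}\kappa_Y^*$. This is the component of $\binom{\alpha^{1/2}xa}{-\beta^{1/2}xb}$ orthogonal to the first column of $W$. By (N) and Lemma~\ref{lem:stable}(i),
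$$\|M^*M-1\|_2\ge\eps\big(\|\alpha_Y-\alpha\|+\dist(\kappa_Y,\IC\kappa)\big).$$
The right side extends continuously to the Grassmannians. As $Y=\alpha_Y^{-1}\kappa_Y$ and $YY^*=\alpha_Y^{-1}-1$, it vanishes only on the circle $Y=e^{it}\alpha^{-1}\kappa$, and it dominates the distance to this circle. The manifold has real dimension $2d$, so the integral is $O(N^{-(2d-1)/2})$.
\end{proof}

\section{Conditioning on an eigenvalue}

\subsection{The Kac--Rice formula}
Let $c$ be a system over $M_N$. For $\chi\in\IC^{mN}$, view $a\chi$ as a family of $m_i\times N$ matrices $v_i$, and put
$$X_a=\bigoplus_iv_iv_i^*\in\cB,\qquad J=\prod_i\det(v_iv_i^*)^{m_i}.$$
Define $X_b$ in the same way, and let $\cQ=X_a-X_b$, so that $\Tr(s\cQ)=\langle\chi,Q(s)\chi\rangle$. Write $\xi=\chi/|\chi|$. When $X_a,X_b>0$, we denote by $\PP_\xi$ the Haar measure pinned by $UX_b^{-1/2}b\chi=X_a^{-1/2}a\chi$. If $\cQ=0$, this condition reads $(a-Ub)\xi=0$.

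Choose a split of each $\gamma>0$, and let $\chi$ be a centered complex Gaussian vector with covariance $\Sigma/N$. Define a measure on unit vectors by
\begin{equation}\label{eq:Lambda}
\Lambda_c(T)=\int_{\det\gamma=1}e^{-N\Psi(\alpha,\beta)}\,\E\big[J\,\delta(\cQ)\,T(\xi)\big]\,d\gamma,
\end{equation}
where $d\gamma$ is the invariant measure. It does not depend on the splits, because $\langle\chi,\Sigma^{-1}\chi\rangle=\Tr\gamma X_a$ when $\cQ=0$.

For a nondegenerate modification, $Q(s)$ has at least $\eps N$ eigenvalues of modulus at least $\eps\|s\|$. By a net argument, $\min_{\|s\|=1}|Q(s)\chi|$ then has finite negative moments up to order $\eps N$. So the critical points of $\cQ$ carry no mass, and $\delta(\cQ)$ may be computed either by the coarea formula or by mollifying.

\begin{Lemma}\label{lem:KR}
Let $c(t)$ be a holomorphic family of systems over $M_N$. Suppose that each of them is, up to an invertible right factor, a nondegenerate modification of some $c_N(z)$. Almost surely the zeros of $f(t)=\det(a(t)-Ub(t))$ are simple, and for $\Phi\ge0$
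$$\E\sum_{f(t)=0}\Phi(t,U)=C_0\int d^2t\int\Lambda_{c(t)}(d\xi)\,\E_\xi\big[|f'(t)|^2\Phi(t,U)\big].$$
The constant $C_0$ depends only on the $m_i$.
\end{Lemma}

\begin{proof}
Consider the solutions $(t,\xi,U)$ of $a(t)\xi=Ub(t)\xi$. Suppose that the range of $X_a=X_b$ is $V\ne\IC^m$. By Lemma~\ref{lem:stable}(ii), the possible $(t,V,\xi)$ form a set of real dimension at most $2N(\dim V-\eps)+O(1)$, and each imposes $2N\dim V-O(1)$ conditions on $U$. Likewise the critical points of $\cQ$ form a set of dimension at most $2N(m-\eps)+O(1)$, and those with $X_a>0$ impose $2Nm-d$ conditions. For almost every $U$, neither situation occurs.

At the other solutions, $(\xi,U)\mapsto a\xi-Ub\xi$ is a submersion. The Jacobian of this map with respect to $t$ and the line $\IC\xi$ is $|f'(t)|^2$. Sard's theorem gives the simplicity of the zeros. By the area formula, the expected sum is the integral over $t$ and over projective space of $\E[\delta(a\xi-Ub\xi)|f'(t)|^2\Phi]$.

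For fixed $\chi$, the vector $Ub\chi$ is uniform among those with Gram matrix $X_b$. By the Wishart integral, its density at $a\chi$ is
$$\pi^{-mN}J\,\delta(\cQ)\int_{\gamma>0}e^{-\Tr\gamma X_a}(\det\gamma)^N\,d\gamma ,$$
with a normalization of the invariant measure that does not depend on $N$. The resulting measure on pairs $(\chi,\gamma)$ is invariant under $(\chi,\gamma)\mapsto(r\chi,r^{-2}\gamma)$. We may therefore fix the scale by $\det\gamma=N^m$ instead of $|\chi|=1$. Replacing $\gamma$ by $N\gamma$ and normalizing the Gaussian density gives \eqref{eq:Lambda}.
\end{proof}

\subsection{The law of the eigenvector}
Put $\ell_N(z)=N^{1/2}e^{-N\phi_N(z)}$. Let $\Lambda_N^0$ be the law of $\xi$ when $\chi$ is the Gaussian vector attached to the critical point of $c_N(z_0)$ with $\det\gamma=1$. For this law $X_a$ and $X_b$ converge in probability to a positive definite matrix, by \eqref{eq:crit}.

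\begin{Proposition}\label{prop:mass}\leavevmode
\begin{itemize}
\item[(i)] For a nondegenerate modification $c$ of $c_N(z)$ and a unit vector $\eta$,
$$\int(1+N|\eta^*\xi|^2)\,\Lambda_c(d\xi)\le C\ell_N(z).$$
\item[(ii)] There is a constant $C_1$ such that, for $z_N\to z_0$ and any uniformly bounded equicontinuous sequence of functions $T_N$,
$$\Lambda_{c_N(z_N)}(T_N)=\ell_N(z_N)\big(C_1\Lambda_N^0(T_N)+o(1)\big).$$
\end{itemize}
\end{Proposition}

\begin{proof}
Suppose that $K^{-1}\le\Sigma\le K$, and let $0<h\le1$. For any fixed $\chi_0$, the Fourier transform of the law of $\cQ(\chi_0+h\chi)$ has modulus at most
\begin{equation}\label{eq:fourier}
\det\big(1+h^4N^{-2}(\Sigma^{1/2}Q(s)\Sigma^{1/2})^2\big)^{-1/2}\le\Big(1+\frac{\eps h^4\|s\|^2}{K^2N^2}\Big)^{-\eps N}.
\end{equation}
So this law has a density bounded by $C(K/h^2)^dN^{d/2}$. Write $\chi=(\chi_1+\chi_2)/\sqrt2$ with independent copies $\chi_1,\chi_2$, and condition on each of them in turn. For every seminorm $|\cdot|_*$ and fixed $j$ we get
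\begin{equation}\label{eq:weight}
\E\big[|\chi|_*^j\,\delta(\cQ)\big]\le CK^dN^{d/2}\,\E|\chi|_*^j .
\end{equation}

(i) Let $\gamma_N$ be the value of $\gamma$ at the critical point of $c_N(z)$, and let $r$ be the invariant distance from $\gamma$ to $\gamma_N$. Take the splits given by Lemma~\ref{lem:split} for $c_N(z)$. Then $K\le Ce^{Cr}$. A modification changes $N\Psi$ by at most $C(1+r)$, so
$$N\Psi\ge N\phi_N(z)+\eps N\min(r,r^2)-C(1+r).$$
We also have
$$J(1+N|\eta^*\xi|^2)\le C\big(|\chi|^{2d}+N^d|\eta^*\chi|^{2d}\big).$$
By \eqref{eq:weight}, the Gaussian expectation to be estimated is at most $Ce^{Cr}N^{d/2}$. The space of $\gamma$ has dimension $d-1$ and at most exponential volume growth, and (i) follows.

(ii) By the same bounds, the region $r>R/\sqrt N$ is negligible as $R\to\infty$. In the remaining region we use the split which maximizes $\Psi$, for which $\E\cQ=0$. The Fourier transform of the law of $\sqrt N\cQ$ then converges to that of a fixed nondegenerate Gaussian law, and it is dominated by \eqref{eq:fourier}. So $N^{-d/2}\E\,\delta(\cQ)$ has a positive limit.

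We claim that $S_N=J\,T_N(\xi)$ satisfies
\begin{equation}\label{eq:conc}
\E\big[|S_N-\E S_N|\,\delta(\cQ)\big]=o(N^{d/2}).
\end{equation}
By \eqref{eq:weight} we may truncate at large $|\chi|$. By equicontinuity we may then assume that the $S_N$ are uniformly Lipschitz. Write $\chi=\sqrt{1-h^2}\,\chi_1+h\chi_2$ with $h\le1/2$, so that
$$|S_N(\chi)-\E S_N|\le|S_N(\chi_1)-\E S_N|+Ch(|\chi|+|\chi_2|).$$
The first term has mean $O(N^{-1/2})$ by the Poincar\'e inequality. Conditioning on $\chi_1$, it contributes $O(h^{-2d}N^{(d-1)/2})$ to \eqref{eq:conc}. The second contributes $O(hN^{d/2})$, by \eqref{eq:weight} and by conditioning on $\chi_2$. Letting $N\to\infty$ and then $h\to0$ proves the claim.

Finally $J$ converges to a constant, and $\Sigma$ is within $o(1)$ of the matrix defining $\Lambda_N^0$. So $\E S_N$ is a constant times $\Lambda_N^0(T_N)$, up to $o(1)$. The maximum of $\Psi$ over splits has a nondegenerate minimum $\phi_N(z_N)$ at $\gamma_N$, with a convergent Hessian. Laplace's method concludes the proof.
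\end{proof}

\subsection{Ratios of characteristic polynomials}
Let $\PP_\xi$ be defined by a system $c$ with $\cQ=0$, and let $\tilde c$ be a modification of $c_N(w)$. Almost surely $(\tilde a-U\tilde b)\xi=((\tilde a-a)-U(\tilde b-b))\xi$. By linearity in the direction $\xi$, $\det(\tilde a-U\tilde b)$ is $|(\tilde c-c)\xi|$ times the determinant attached to another modification of $c_N(w)$. Proposition~\ref{prop:second} gives
\begin{equation}\label{eq:deflate}
\E_\xi|\det(\tilde a-U\tilde b)|^2\le C\,|(\tilde c-c)\xi|^2\,N^{1/2}e^{N\phi_N(w)} .
\end{equation}

\begin{Proposition}\label{prop:ratio}
For $z,w\in\Omega$,
$$\E\Big|\frac{f_N(w)}{f_N(z)}\Big|\le C\big(1+\sqrt N|w-z|\big)\,e^{N(\phi_N(w)-\phi_N(z))/2}.$$
\end{Proposition}

\begin{proof}
Choose unit vectors $\eta\in\IC^{mN}$ and $\eta'\in\IC^{2mN}$, with $\eta'$ orthogonal to the range of $c_N(z)$. The family $c_N(z)+t\eta'\eta^*$ has determinant $f_N(z)+tf^\sharp$, where $f^\sharp$ is the determinant attached to $c^\sharp=c_N(z)(1-\eta\eta^*)+\eta'\eta^*$. Lemma~\ref{lem:KR}, applied to constant families, shows that $f_N(z)$ and $f^\sharp$ are almost surely nonzero. So there is exactly one zero $t$.

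Let $\hat c_t$ be obtained from $c_N(z)+t\eta'\eta^*$ by dividing the image of $\eta$ by $(1+|t|^2)^{1/2}$. It is a nondegenerate modification of $c_N(z)$, uniformly in $t$, and $N\Psi$ has decreased by $\log(1+|t|^2)$. At the zero $|f_N(z)|=|tf^\sharp|$, so Lemma~\ref{lem:KR} gives
$$\E\Big|\frac{f_N(w)}{f_N(z)}\Big|=C_0\int\frac{d^2t}{|t|(1+|t|^2)}\int\Lambda_{\hat c_t}(d\xi)\,\E_\xi|f^\sharp f_N(w)| .$$
Both $c^\sharp$ and $c_N(z)$ agree with $\hat c_t$ on $\eta^\perp$. By \eqref{eq:deflate},
\begin{align*}
\E_\xi|f^\sharp|^2&\le C|\eta^*\xi|^2N^{1/2}e^{N\phi_N(z)},\\
\E_\xi|f_N(w)|^2&\le C(|\eta^*\xi|+|w-z|)^2N^{1/2}e^{N\phi_N(w)} .
\end{align*}
By the Cauchy--Schwarz inequality and Proposition~\ref{prop:mass}(i), the inner integral is at most
$$CN\big(N^{-1}+N^{-1/2}|w-z|\big)e^{N(\phi_N(w)-\phi_N(z))/2},$$
and the integral in $t$ converges.
\end{proof}

\section{The local limit}

We now prove Theorem~\ref{thm:main}. Put $\theta=\pi\rho$, which is nonnegative since $\phi$ is subharmonic. By Taylor's formula there are polynomials $\psi_N$ of degree at most two such that, locally uniformly,
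$$N\phi_N(z_0+\zeta/\sqrt N)=2\Re\psi_N(\zeta)+\theta|\zeta|^2+o(1).$$
Let $g_N(\zeta)=e^{-\psi_N(\zeta)}f_N(z_0+\zeta/\sqrt N)$.

By Proposition~\ref{prop:ratio} and the submean inequality, the supremum of $|g_N/g_N(0)|$ on any disk has bounded expectation. So $g_N/g_N(0)$ is a tight sequence of random entire functions. By Jensen's formula, the number of its zeros in a disk has a bounded exponential moment, so convergence in law will imply convergence of the correlation measures. Let $g$ be a limit in law along a subsequence. By Fatou's lemma,
\begin{equation}\label{eq:limratio}
\E|g(\omega)/g(\zeta)|\le C(1+|\omega-\zeta|)\,e^{\theta(|\omega|^2-|\zeta|^2)/2}.
\end{equation}
It remains to show that the zeros $\zeta_j$ of $g$ have law $\Gin_\rho$.

\subsection{Moving one eigenvalue}
Fix $D=\{|\zeta|<R\}$. For a holomorphic function $G\not\equiv0$, let $\pi_G$ be the probability measure on $D$ with density proportional to $|G(\zeta)|^2e^{-\theta|\zeta|^2}$. Put $g_j(\zeta)=g(\zeta)/(\zeta-\zeta_j)$.

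\begin{Lemma}\label{lem:move}
For every bounded Borel function $\Phi(\zeta,G)$ which is unchanged when $G$ is multiplied by a nonzero constant,
$$\E\sum_{\zeta_j\in D}\Phi(\zeta_j,g_j)=\E\sum_{\zeta_j\in D}\int\Phi(\zeta,g_j)\,\pi_{g_j}(d\zeta).$$
\end{Lemma}

\begin{proof}
It suffices to treat $\Phi$ which is continuous in $\zeta\in\bar D$ and in $G$, for locally uniform convergence on $2D$. Let $\|G\|$ be the supremum of $|G|$ on $2D$. The function $\hat\Phi(\zeta,G)=|G(\zeta)|^2\Phi(\zeta,G)$ is continuous, also at $G=0$, and homogeneous of degree two. By Montel's theorem, for every $h>0$,
\begin{equation}\label{eq:montel}
|\hat\Phi(\zeta,G)-\hat\Phi(\zeta,G')|\le h(\|G\|^2+\|G'\|^2)+C_h\|G-G'\|^2 .
\end{equation}

Let $L(w)=a_N(w)-Ub_N(w)$ and
$$F_{z,\xi}(w)=\det\Big(L(w)(1-\xi\xi^*)+\frac{L(w)-L(z)}{w-z}\,\xi\xi^*\Big).$$
When $L(z)\xi=0$ this equals $f_N(w)/(w-z)$. Put
$$G_{z,\xi}(\zeta)=N^{-1/4}e^{-\psi_N(\zeta)}F_{z,\xi}(z_0+\zeta/\sqrt N),$$
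with $U$ distributed according to the measure $\PP_\xi$ of $c_N(z)$. As $F_{z,\xi}(w)$ is the determinant attached to a modification of $c_N(w)$, Proposition~\ref{prop:second} and the submean inequality give $\E_\xi\|G_{z,\xi}\|^2\le C$.

Let $(z,\xi)$ and $(z',\xi')$ be at distance $\delta$, with Gram matrices in a fixed compact set of positive definite matrices. The orthonormal frames defining the two pinned measures are at distance $O(\delta)$. We can therefore couple these measures by $U'=R_1UR_2$, where the $R_j$ are deterministic unitaries, and $R_j-1$ has bounded rank and norm $O(\delta)$. Up to the factor $\det R_1=1+O(\delta)$, both $F_{z,\xi}(w)$ and $F_{z',\xi'}(w)$ are then determinants, with the same $U$, attached to modifications of $c_N(w)$ at distance $O(\delta)$. Along the line joining these modifications the determinant is a polynomial of bounded degree. Interpolate it at points a unit distance apart, and apply Proposition~\ref{prop:second} at each of them. This gives
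$$\E\|G_{z,\xi}-G_{z',\xi'}\|^2\le C\delta^2 .$$
By \eqref{eq:montel}, $\E_\xi\hat\Phi(\zeta,G_{z,\xi})$ is bounded, and it is equicontinuous in $(z,\xi)$ where the Gram matrices stay in a compact set. Proposition~\ref{prop:mass}(ii), applied to a cutoff function of the Gram matrices, shows that the other $\xi$ are negligible.

Now apply Lemma~\ref{lem:KR} to $c_N(z)$, with $z=z_0+\zeta/\sqrt N$. We have
$$\ell_N(z)\,|F_{z,\xi}(z)|^2\,d^2z=|G_{z,\xi}(\zeta)|^2e^{-\theta|\zeta|^2+o(1)}\,d^2\zeta .$$
Let $G_N=G_{z_0,\xi}$ with $\xi$ of law $\Lambda_N^0$, and set $G_N=0$ if a Gram matrix is singular. By Proposition~\ref{prop:mass}(ii), the left side of the lemma, formed with $g_N$ in place of $g$, equals
$$C_0C_1\,\E\int_D\Phi(\zeta,G_N)\,|G_N(\zeta)|^2e^{-\theta|\zeta|^2}\,d^2\zeta+o(1).$$
The integral is unchanged when $\Phi$ is replaced by $\int\Phi(\cdot,G)\,d\pi_G$. So the lemma holds for $g_N$ up to $o(1)$. The same computation shows that the zeros of $g_N$ have locally bounded intensity, so $g$ almost surely has no zero on $\partial D$. Since the numbers of zeros are uniformly integrable, we can pass to the limit.
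\end{proof}

Let $n$ be the number of zeros of $g$ in $D$. List them in uniformly random order, and write $g=h\prod_{j\le n}(\cdot-\zeta_j)$. Condition on $n$, and on $h$ up to a constant factor. Lemma~\ref{lem:move} says that the law of each $\zeta_j$ given the others is the same as for the density
$$\mathrm{const}\cdot\prod_{i<j}|\zeta_i-\zeta_j|^2\prod_j|h(\zeta_j)|^2e^{-\theta|\zeta_j|^2}\quad\text{on }D^n .$$
In particular the zeros are distinct. Divide their joint law by this density. The resulting measure is a product with Lebesgue measure in each coordinate, hence a multiple of Lebesgue measure. So the joint law has the displayed density.

Thus the zeros in $D$ are conditionally determinantal. Their kernel is that of the projection $\Pi$ of $L^2(D,e^{-\theta|\zeta|^2}d^2\zeta)$ onto
$$\cH=h\cdot\{\text{polynomials of degree}<n\}=\operatorname{span}\{g_j:\zeta_j\in D\}.$$

\subsection{Filling the Fock space}
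Let $\Pi_0\ge\Pi$ be the projection onto all holomorphic functions in this $L^2$ space. The normalized monomials $e_l$ form an orthonormal basis of its range. As $R\to\infty$, the kernel of $\Pi_0$ converges locally uniformly to $\frac\theta\pi e^{\theta\zeta\bar\omega}$, which is the kernel of $\Gin_\rho$ with respect to the Gaussian weight. If $\theta=0$, the intensity of the zeros is therefore zero and we are done. Suppose that $\theta>0$.

For a polynomial $\varphi$, the Lagrange interpolant
$$I=\sum_{\zeta_j\in D}\frac{\varphi(\zeta_j)}{g'(\zeta_j)}\,g_j$$
belongs to $\cH$. By the residue theorem, for $\omega\notin\partial D$,
$$1_D(\omega)\varphi(\omega)-I(\omega)=\frac1{2\pi i}\int_{\partial D}\frac{g(\omega)}{g(\zeta)}\,\frac{\varphi(\zeta)}{\zeta-\omega}\,d\zeta .$$
From \eqref{eq:limratio} we deduce
$$\E\int_{|\omega|<R+1}|\varphi-I|\,e^{-\theta|\omega|^2/2}\,d^2\omega\le CR^Ce^{-\theta R^2/2}.$$
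For an entire function $F$, the quantity $|F(\omega)|e^{-\theta|\omega|^2/2}$ is at most $C$ times its integral over the unit disk centered at $\omega$. So the last integral controls the norm of $\varphi-I$ in $L^2(D,e^{-\theta|\zeta|^2}d^2\zeta)$. It follows that $\E\|(1-\Pi)e_l\|^2\to0$ for each $l$, as $R\to\infty$.

Let $D_1$ be a fixed disk centered at $0$. The $e_l$ are also orthogonal on $D_1$. So the positive operator $1_{D_1}(\Pi_0-\Pi)1_{D_1}$ has trace
$$\sum_l\|1_{D_1}e_l\|^2\,\|(1-\Pi)e_l\|^2 .$$
The numbers $\|1_{D_1}e_l\|^2$ decrease with $R$ and are summable, so this trace tends to zero in mean. Laplace functionals of determinantal processes are Fredholm determinants, which are continuous for the trace norm. Hence the law of the zeros of $g$ in $D_1$, which does not depend on $R$, is that of $\Gin_\rho$. Theorem~\ref{thm:main} is proved.\qed

\section{Free group case}

For any field $\mathbb F$, the ring $R=\mathbb F[F_k]$ is a free ideal ring: its one-sided ideals are free, of unique rank \cite{Le}. We use the following facts from \cite[Chapter 3]{Co}. A square matrix over $R$ is \emph{full} if it does not factor through a smaller size. The cokernels of full matrices, called \emph{torsion modules}, form an abelian category, with the usual kernels, sums and quotients. Every object of this category has finite length. The length is additive over the diagonal blocks of a triangular matrix, and it vanishes only for invertible matrices. The torsion submodules of $R/Rf$ are the modules $Rg/Rf$, where $g$ is a right factor of $f$.

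The next lemma is an analogue, for group algebras, of Vol\v ci\v c's free Bertini theorem \cite{Vo}.

\begin{Lemma}\label{lem:bertini}
Let $p$ be as in Theorem~\ref{thm:free}, and let $\bar{\mathbb K}$ be the algebraic closure of $\mathbb K=\IC(z)$. Then $p-z$ is not a product of two non-units of $\bar{\mathbb K}[F_k]$.
\end{Lemma}

\begin{proof}
We first work over $\mathbb K$. Since $\IC[F_k]$ is a domain, denominators can be cleared as in Gauss's lemma, and we may assume that a factorization takes place in $\IC[F_k][z]$. One of the factors is then independent of $z$. Comparing the coefficients of $z$ shows that it is a unit.

Let $M=\mathbb K[F_k]/\mathbb K[F_k](p-z)$. It is obtained from $\IC[F_k]$, on which $z$ acts by right multiplication by $p$, by inverting the nonzero polynomials in $z$. Its endomorphisms correspond to the elements $q/h(z)$ killed by $p-z$, that is, to those with $pq=qp$. By hypothesis $\operatorname{End}M=\mathbb K$.

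Let $\mathbb K'$ be a finite Galois extension of $\mathbb K$, and let $M'=\mathbb K'\otimes M$. The sum of the simple torsion submodules of $M'$ comes from a principal left ideal which is stable under the Galois group. This ideal is therefore extended from a left ideal of $\mathbb K[F_k]$, which must be free of rank one. The latter ideal strictly contains $\mathbb K[F_k](p-z)$, so by the first paragraph it is the whole ring. Thus $M'$ is a direct sum of simple torsion modules. As $\operatorname{End}M'=\mathbb K'$, there is only one summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Formula \eqref{eq:lin} gives matrices $a,b$ over $\mathbb K$ such that $a-ub$ has the same cokernel as $p-z$. Over $\bar{\mathbb K}$, call $V=\bigoplus V_i$ destabilizing if it is nonzero and proper, and if $a$ and $b$ both map some subspace of dimension $\dim V$ into $V$. If such a $V$ exists, a change of gauge makes $a$ and $b$ block triangular. Repeating this, we obtain diagonal blocks $a_j-ub_j$ without destabilizing subspaces. Each block is full, so $\binom{a_j}{b_j}$ is injective. By Lemma~\ref{lem:bertini}, all blocks except one, say the first, are invertible over $\bar{\mathbb K}[F_k]$.

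The entries of these blocks, of their inverses and of the changes of gauge are algebraic functions of $z$. Outside a finite set they are locally holomorphic and semialgebraic, the gauges are invertible and the columns are injective. The first block also satisfies (S) outside a finite set. Indeed, since Grassmannians are projective, the existence of a destabilizing subspace is a Zariski closed condition, and it fails at the generic point.

The invertible blocks contribute no eigenvalues. Their $\log\Delta$ is harmonic, because both it and its negative are subharmonic. So locally the eigenvalues of $p(U_1,\dots,U_k)$ are the zeros of $\det(a_1(z)-Ub_1(z))$, and $\mu_p=\frac1{2\pi}\nabla^2\log\Delta(a_1(z)-ub_1(z))$. By Proposition~\ref{prop:generic}, the first block is regular at every point of $\operatorname{supp}\mu_p$ outside a closed null set. The density of $\mu_p$ is real analytic near these points and not identically zero. We add its zeros to $\Gamma$ and apply Theorem~\ref{thm:main}.
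\end{proof}

\section{Other examples}

\begin{Example}[Adding a Haar unitary]
For $x+u_1$ take $m=1$, $a=z-x$ and $b=1$. Condition (S) is empty. The function $\Psi(\alpha,1-\alpha)=\tau\log(\alpha|z-x|^2+1-\alpha)$ is concave, and the system is regular exactly when
$$\|(z-x)^{-1}\|_2^{-1}<1<\|z-x\|_2 .$$
This is the strict form of the condition by which Biane and Lehner \cite[Section 4]{BL} describe the spectrum. At such points Theorem~\ref{thm:main} applies to $X_N+U_1$, for any bounded sequence $X_N$ converging in $*$-distribution to $x$.
\end{Example}

\begin{Example}[Free sums]
For $x+u_1yu_1^*$ take $k=1$, $m=2$ and
$$a=\begin{pmatrix}1&0\\z-x&0\end{pmatrix},\qquad b=\begin{pmatrix}0&1\\0&y\end{pmatrix}.$$
Condition (S) says that $\dim\ker(z-x-t)+\dim\ker(y-t)<1$ for all $t\in\IC$. For normal $x$ and $y$, (N) fails only when $\sigma(z-x)\cup\sigma(y)$ lies on a circle or a line.

Consider the last example of \cite{BL}, the sum of the generators of $\mathbf Z_2*\mathbf Z_3$, with $\cM=M_6$. Here (S) always holds, since $\frac12+\frac13<1$, and (N) holds for $z\ne0$. By Proposition~\ref{prop:generic}, the Brown measure is absolutely continuous on $\IC\setminus\{0\}$. The matrix model has Ginibre statistics at almost every point of its support.
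\end{Example}

\begin{Example}[Random walks on free groups]
Let $k\ge2$ and $p=\sum_i(\sigma_iu_i+\sigma_i'u_i^{-1})$. Suppose that all coefficients are nonzero and that $|\sigma_i|\ne|\sigma_i'|$ for some $i$. Take $m_i=2$, and on the hyperplane
$$\ell:=\sum_i(\sigma_iy_i+\sigma_i'y_i')-zx=0$$
of $\IC^{2k+1}$ put $a=(y_i,x)_i$ and $b=(x,y_i')_i$. The equation $a\xi=Ub\xi$ is the eigenvalue equation for $p$.

Let $V\ne0,\IC^{2k}$ be graded, and let $j<k$ be the number of its two-dimensional components. Let $E\subset\IC^{2k+1}$ be defined by $a,b\in V$. If $x$ vanishes on $E$, then $E$ is spanned by at most $\dim V$ coordinate vectors, on which $\ell\ne0$. Otherwise $\dim V=k+j$ and $\dim E=1+2j$, and $\ell$ is nonzero on $E$ when $j\ge1$. In all cases $\nu(V)<\dim V$, so (S) holds.

Suppose that $Q(s)$ vanishes on the hyperplane. As a form on $\IC^{2k+1}$ it is then $\Re(\bar\ell\ell')$ for some linear form $\ell'$. Its restriction to $x=0$ is diagonal and of rank at most two. Since $2k>2$ and no coefficient of $\ell$ vanishes there, this restriction is zero. So the diagonal entries of $s$ vanish, and $Q(s)=\Re(t\bar\ell x)$ for some $t\in\IC$. Comparing coefficients gives $|t\sigma_i|=2|(s_i)_{12}|=|t\sigma_i'|$ for all $i$. Hence $t=0$ and $s=0$, so (N) holds for every $z$.

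By Proposition~\ref{prop:generic}, $\mu_p$ is absolutely continuous. By Theorem~\ref{thm:main}, the eigenvalues of $\sum_i(\sigma_iU_i+\sigma_i'U_i^*)$ have Ginibre statistics at $\mu_p$-almost every point.
\end{Example}

Finally, an independent family of random matrices, each invariant under unitary conjugation, can be written as $U_iD_iU_i^*$ with the $D_i$ independent of the $U_i$. If the $D_i$ are almost surely bounded and convergent in joint $*$-distribution, we may condition on them. Theorem~\ref{thm:main} thus gives the limit law at regular points for polynomials in such ensembles as well.

\end{document}
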